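\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}^3}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}

\title{A stable non-polyhedral soap film cone in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $3$-dimensional cone in $\R^4$ which obeys Plateau's laws away from the origin, is strictly stable, and is not polyhedral. Thus Almgren's theorem on the flatness of stable cones in $\R^4$ fails for soap films. Four is the lowest dimension in which such a cone can exist.
\end{abstract}

\maketitle

\section{Introduction}

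The singularities of minimizing soap films in $\R^3$ were classified by Taylor \cite{Taylor} in the interior, and by De Lellis and Glaudo \cite{DLG1,DLG2} along a wetted wire. Both results start from the fact that the link of a stationary $2$-dimensional cone is a geodesic net, so that every candidate is polyhedral.

In $\R^4$ the link is a complex of minimal surfaces, and the classification is open. The polyhedral minimizers are known \cite{Valfells}, so the missing step is to decide whether the faces must be flat. For a smooth embedded link, stability alone forces flatness, by a theorem of Almgren \cite{Almgren} which Simons \cite{Simons} extended up to $\R^7$. We show that this is false as soon as Plateau junctions are allowed.

\subsection{Main theorem}

\begin{definition}[Stable Plateau cones]
A {\em Plateau cone} $E\subset\R^4$ is the cone over a finite $2$-dimensional complex $\Sigma$ embedded in $\St$ such that:
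\begin{itemize}
\item the closed faces are minimal surfaces of class $C^{1,\alpha}$, smooth away from the vertices;
\item along every edge three faces meet, at angles of $\frac{2\pi}3$;
\item at every vertex the tangent cone to $\Sigma$ is the cone over the edges of a regular tetrahedron.
\end{itemize}
Such a cone is stationary. It is {\em stable} if, for every ball $B$ and every $Y\in C_c^\infty(B,\R^4)$,
\[
\delta^2E(Y):=\frac{d^2}{d\tau^2}\Big|_{\tau=0}\Ha^3\big((\mathrm{id}+\tau Y)(E\cap B)\big)\geq0\,.
\]
\end{definition}

\begin{theorem}\label{t:main}
There is a Plateau cone $E\subset\R^4$ with the following properties.
\begin{itemize}
\item[(a)] Its link has the combinatorics of the $2$-skeleton of the product of a triangle and a pentagon. It consists of $15$ quadrilaterals, $5$ triangles and $3$ pentagons, which divide $\St$ into $8$ chambers.
\item[(b)] The second fundamental form of the quadrilaterals vanishes nowhere. In particular, $E$ is not polyhedral.
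\item[(c)] $E$ is strictly stable: if $n$ is a unit normal to $E$, then
\[
\delta^2E(Y)\geq\frac1{200}\int_E\frac{(Y\cdot n)^2}{|x|^2}\,d\Ha^3\qquad\text{for every $Y\in C^\infty_c(\R^4,\R^4)$.}
\]
\end{itemize}
\end{theorem}

All the faces have the same surface tension. The variations in (c) need not be symmetric, and they may move the junctions and the origin.

The theorem does not say that $E$ is Almgren minimizing, and we leave open whether all minimizing cones in $\R^4$ are polyhedral. It shows that the polyhedral list of stable candidates is incomplete, and that polyhedrality cannot be deduced from the second variation. Cones which are not minimizing are also of interest in their own right: in $\R^3$, some of them are observed in the experiments of \cite[Section 1.3]{DLG1}.

\subsection{The main idea}
Write $x=(z,w)\in\R^2\times\R^2$. Place an equilateral triangle in the $z$-plane and a regular pentagon in the $w$-plane, both centered at the origin and with unit sides. Their convex hull has $15$ further edges, all of length
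\[
\Big(\frac13+\frac1{4\sin^2(\pi/5)}\Big)^{1/2}=1.028\ldots
\]
If this number were $1$, the walls of the normal fan of the hull would form a polyhedral Plateau cone. We correct the small error in the angles by bending the $15$ corresponding walls.

The competitors of \cite{DLG2} move the faces of a cone parallel to themselves, and in $\R^3$ a logarithmic cutoff localizes such motions at almost no cost. In $\R^4$ the cutoff has a definite cost, given by the constant $\frac14$ in Hardy's inequality. We show that this cost exceeds the destabilizing effect of the bending. The curved faces are not explicit, and we have no pointwise bound for their curvature. The proof avoids such a bound by means of two vector fields which have the same flux through the edges.

\subsection{Sketch of the proof}\label{s:sketch}
Let $\beta_0:=\arcsin\sqrt{3/8}$. For $\beta\in[\frac\pi5,\beta_0]$ set $q_1:=\frac1{\sqrt3}$, $q_3:=\frac1{2\sin\beta}$, and
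\[
m_1:=\big(\tfrac{\sqrt3}2,-\tfrac12,0,0\big),\qquad m_2:=(0,0,\sin\beta,-\cos\beta),\qquad q:=(q_1,0,-q_3,0)\,.
\]
Then $q\cdot m_1=\frac12$, $q\cdot m_2=-\frac12$, and $|q|\geq1$, with equality only for $\beta=\beta_0$.

Let $D:=[0,\sqrt3]\times[0,\tan\beta]$. A positive function $u\in W^{2,3}(D)\subset C^{1,1/3}(D)$ defines an embedded {\em $\beta$-quadrilateral} $F\subset\St$, with position $x$ and unit normal $n$ given, up to positive factors, by
\begin{equation}\label{e:graph}
x\sim(1,s,u,tu),\qquad n\sim\Big(u-su_s,\ u_s,\ -1-\frac{tu_t}u,\ \frac{u_t}u\Big),\qquad(s,t)\in D\,.
\end{equation}
Thus $F$ lies in the wedge $\{0\le\arg z\le\frac\pi3,\ 0\le\arg w\le\beta\}$. Its sides $\gamma_1:=\{s=\sqrt3\}$ and $\gamma_2:=\{t=\tan\beta\}$ lie in $m_1^\perp$ and $m_2^\perp$, and they meet at a corner $V$. We call $F$ {\em balanced} if it is minimal and
\begin{equation}\label{e:bc}
n_2=0\text{ on }\{s=0\},\quad n_4=0\text{ on }\{t=0\},\quad n\cdot m_1=\tfrac12\text{ on }\gamma_1,\quad n\cdot m_2=-\tfrac12\text{ on }\gamma_2\,.
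\end{equation}
In this case $F$ and its mirror images under $x_2\mapsto-x_2$ and $x_4\mapsto-x_4$ form a larger minimal quadrilateral $\hat F$, made of four copies of $F$. By elliptic regularity, $\hat F$ is smooth except at the four copies of $V$. We denote by $S:=dn$ the shape operator and by $\nu$ the outer conormal. The geodesic curvature of a boundary curve with curvature vector $H$ is $-H\cdot\nu$.

The first proposition is proved in Sections \ref{s:bounds} and \ref{s:existence}.

\begin{proposition}[The curved face]\label{p:face}
For $\beta=\frac\pi5$ there is a balanced quadrilateral $F$ whose principal curvatures are $\pm k$, with $k>0$ on $F\setminus\{V\}$. The geodesic curvature of $\gamma_1$ and $\gamma_2$ in $F$ is $\kappa:=k/\sqrt3$, and
\begin{equation}\label{e:dn}
\partial_\nu n=\kappa(2m_1-n)\ \text{ on }\gamma_1,\qquad\partial_\nu n=-\kappa(n+2m_2)\ \text{ on }\gamma_2\,.
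\end{equation}
Moreover, everywhere on $F$,
\begin{gather}
n_1\geq0.524,\quad-n_3\geq0.816,\quad n_2\le0\le n_4\le0.032\,|n_3|,\quad n_1+\sqrt3\,n_2\geq0.487,\label{e:bounds}\\
0.0259\le q\cdot n-1\le0.0281\,.\label{e:psi}
\end{gather}
\end{proposition}

Let $F_1\subset m_1^\perp$ be the union of the shortest arcs joining $\gamma_1$ to the point $(\frac12,\frac{\sqrt3}2,0,0)$. Let $F_2\subset m_2^\perp$ be the union of those joining $\gamma_2$ to $(0,0,\cos\beta,\sin\beta)$. Both sectors are totally geodesic. For a function $f$ on $F$ set
\[
I(f):=\int_F\big(|\nabla f|^2-2k^2f^2\big)\,.
\]
The core of the paper is the next proposition, proved in Section \ref{s:stability}.

\begin{proposition}[Two inequalities]\label{p:ineq}
Let $F$ be as in Proposition \ref{p:face} and let $\lambda:=0.245$. Let $f$ and $f_0$ be smooth functions on $F$ and $F_2$ respectively, vanishing near $V$. Then
\begin{equation}\label{e:even}
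I(f)+\lambda\int_Ff^2\geq3\int_{\gamma_1}\kappa f^2-\int_{\gamma_2}\kappa f^2\,.
\end{equation}
If $f_0^2=2f^2$ on $\gamma_2$, then also
\begin{equation}\label{e:odd}
I(f)+\lambda\int_Ff^2+\int_{F_2}\big(|\nabla f_0|^2+\lambda f_0^2\big)\geq3\int_{\gamma_1\cup\gamma_2}\kappa f^2\,.
\end{equation}
\end{proposition}

The last ingredient is standard. We include its proof in Section \ref{s:second}, because the faces are not smooth at the vertices.

\begin{proposition}[Reduction to the link]\label{p:second}
Let $E$ be a Plateau cone with link $\Sigma$. For a smooth map $Y:\St\to\R^4$ vanishing near the vertices, let $f:=Y\cdot n$ on each face $M$, and let
\[
Q(f):=\sum_M\Big(\int_M\big(|\nabla f|^2-|S|^2f^2\big)+\int_{\partial M}k_gf^2\Big)\,,
\]
where $k_g$ is the geodesic curvature of $\partial M$ in $M$. If $Q(f)\geq-\lambda\int_\Sigma f^2$ for all such $Y$ and some $\lambda\le\frac14$, then $\delta^2E(Y)\geq(\frac14-\lambda)\int_E|x|^{-2}(Y\cdot n)^2$ for every $Y\in C_c^\infty(\R^4,\R^4)$.
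\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\beta=\frac\pi5$. The reflections in the four walls of the wedge generate a group of order $60$. Let $\Sigma$ be the orbit of $F\cup F_1\cup F_2$. The $60$ copies of $F$ form $15$ copies of $\hat F$. Their union is an embedded torus, since it is a graph over $(\arg z,\arg w)$. The copies of $F_1$ form three pentagonal meridian disks on one side of this torus, and the copies of $F_2$ form five triangular meridian disks on the other side. This gives (a), and (b) holds because $k>0$.

By \eqref{e:bc}, the outer conormal of $F$ is
\begin{equation}\label{e:nu}
\nu=\tfrac1{\sqrt3}(n-2m_1)\ \text{ on }\gamma_1,\qquad\nu=-\tfrac1{\sqrt3}(n+2m_2)\ \text{ on }\gamma_2\,.
\end{equation}
The reflections in $m_1^\perp$ and $m_2^\perp$ map $n$ to $n-m_1$ on $\gamma_1$, and to $n+m_2$ on $\gamma_2$. The outer conormals of $F_1$ and $F_2$ are $-\frac1{\sqrt3}(2n-m_1)$ and $\frac1{\sqrt3}(2n+m_2)$. Hence the three conormals along each edge add up to zero. At $V$, the normals to the six faces are the edges of the tetrahedron with vertices $0$, $n$, $n-m_1$, $-m_2$, which is regular by \eqref{e:bc}. So the cone $E$ over $\Sigma$ is a Plateau cone.

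Since the conormals add up to zero, $\gamma_i$ has geodesic curvature $-2\kappa$ in $F_i$. Let $f$ be as in Proposition \ref{p:second}, with each copy of $F$ oriented by the image of $n$. Consider two copies of $F$ which share a copy of $\gamma_i$. Let $f_1,f_2$ be the restrictions of $f$ to them, pulled back to $F$, and let $f_\pm:=(f_1\pm f_2)/\sqrt2$. On the edge, the restriction $f_0$ of $f$ to the flat face satisfies $f_0^2=(f_1-f_2)^2=2f_-^2$. The boundary integrand in $Q$ is therefore
\[
\kappa(f_1^2+f_2^2-2f_0^2)=\kappa(f_+^2-3f_-^2)\,.
\]
On the copies of $\gamma_1$ we bound it from below by $-3\kappa(f_1^2+f_2^2)$, and we discard the Dirichlet energy on the pentagons. The remaining pieces form $30$ groups, each made of two copies of $F$ and one copy of $F_2$ with a common copy of $\gamma_2$. The contribution of a group is
\[
\Big(I(f_+)-3\int_{\gamma_1}\kappa f_+^2+\int_{\gamma_2}\kappa f_+^2\Big)+\Big(I(f_-)+\int_{F_2}|\nabla f_0|^2-3\int_{\gamma_1\cup\gamma_2}\kappa f_-^2\Big)\,.
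\]
Proposition \ref{p:ineq} gives $Q(f)\geq-0.245\int_\Sigma f^2$, and (c) follows from Proposition \ref{p:second}.
\end{proof}

\subsection{Relation with earlier work}
To our knowledge, $E$ is the first non-polyhedral stable Plateau cone in $\R^4$. The closest results, and the sources of our tools, are the following.
\begin{itemize}
\item The cones over the $2$-skeleta of the regular simplex and of the hypercube are minimizing, by Lawlor and Morgan \cite{LM} and Brakke \cite{Brakke}. The polyhedral candidates were studied by Sullivan \cite{Sullivan} through their dual equilateral polytopes, and our example is a near miss in that picture. The polyhedral minimizers are listed, with numerical comparisons, by Valfells \cite{Valfells}, who credits unpublished work of Brakke.
\item Several neighboring results give flatness. Wang \cite{Wang} proved that orientable stable Plateau surfaces in $\R^3$ with quadratic area growth are flat. Chodosh, Edelen and Li \cite{CEL} proved that minimizing capillary cones in a half-space of $\R^4$ are flat.
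\item Building minimal surfaces in $\St$ by reflection goes back to \cite{Lawson,KPS}. For curved films with Plateau junctions in $\R^3$, see \cite{Huff}. The use of the Hopf differential under a constant angle condition is due to Nitsche \cite{Nitsche}.
\item The second variation formula at triple junctions is well known, see \cite{HMRR,Wang}. The criterion \eqref{e:criterion} is the vector field form of the classical test by positive supersolutions \cite{FCS}.
\end{itemize}
The new points are the bounds of Section \ref{s:bounds} and the vector field of Section \ref{s:stability}. No computer is needed: the decimals below come from elementary arithmetic and are rounded in the safe direction.

\section{A priori bounds for the normal}\label{s:bounds}

In this section $F$ is a balanced $\beta$-quadrilateral on which
\begin{equation}\label{e:open}
n_1>0.51\qquad\text{and}\qquad-n_3>0.815\,.
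\end{equation}
Writing $n=(n_z,n_w)$, we get $|n_2|,|n_4|<0.276$, $|n_z|<0.58$ and $|n_w|<0.87$. Set
\[
\mu:=n_1+sn_2,\qquad\mu':=-n_3-tn_4,\qquad J_1:=(-n_2,n_1,0,0),\qquad J_2:=(0,0,n_4,-n_3)\,.
\]
Both $\mu$ and $\mu'$ are bounded below by a positive constant, and \eqref{e:graph} gives
\begin{equation}\label{e:u}
u=\mu/\mu',\qquad u_s=n_2/\mu',\qquad u_t=un_4/\mu'\,.
\end{equation}
The coordinate fields $\partial_s$ and $\partial_t$ are positive multiples of $J_1^\top$ and $J_2^\top$. Here $\top$ denotes the projection on the tangent plane of $F$, so that $J_i^\top=J_i-(J_i\cdot x)x$.

Recall that $\Delta n=-|S|^2n$ on a minimal surface in $\St$. Hence, for a constant vector $e$, the function $e\cdot n$ is superharmonic if it is positive. The quotient of two such functions satisfies the maximum principle if the denominator does not vanish.

\begin{lemma}\label{l:hopf}
There is a function $k$, which vanishes either identically or nowhere, such that the principal curvatures of $F$ are $\pm k$ and
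\[
n'=-kT\ \text{ on the sides }\{t=\mathrm{const}\},\qquad n'=kT\ \text{ on the sides }\{s=\mathrm{const}\}\,.
\]
Here $T$ is the unit tangent in the direction of increasing $s$ or $t$, and $'$ is the derivative along $T$. The identities \eqref{e:dn} hold with $\kappa=k/\sqrt3$, which is the geodesic curvature of $\gamma_1$ and $\gamma_2$.
\end{lemma}

\begin{proof}
Differentiating \eqref{e:bc} gives $n'\cdot\nu=0$, so the four sides are lines of curvature. Map $F$ conformally onto a rectangle, sending corners to corners. The Hopf differential becomes a holomorphic function which is real on the open sides. It is integrable, because $\int_F|S|<\infty$. By reflection it extends to a doubly periodic function which is even about each corner. An integrable isolated singularity is at worst a simple pole, and an even function has no simple pole at its center. So the function is a real constant, which proves the first claim.

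Since $S$ is trace-free, $\partial_\nu n=-k\nu$ on $\gamma_1$ and $\partial_\nu n=k\nu$ on $\gamma_2$. With \eqref{e:nu} this gives \eqref{e:dn}. The curvature vector $H$ of $\gamma_i$ satisfies $H\cdot m_i=0$ and $H\cdot n=-T\cdot n'$, so \eqref{e:nu} also gives $-H\cdot\nu=\kappa$.
\end{proof}

\begin{lemma}\label{l:rough}
We have $n_1\geq0.514$ and $-n_3\geq0.816$ on $F$. If $\beta<\beta_0$ then $k>0$, and if $\beta=\beta_0$ then $n\equiv q$.
\end{lemma}

\begin{proof}
We call the sides $\{t=\mathrm{const}\}$ horizontal and the other two vertical. The letter $c$ denotes positive constants independent of $F$ and $\beta$.

\medskip

{\bf Step 1. The corner.} We have $|(J_1\cdot x)x_2|\le\frac{\sqrt3}2|n_z|<0.503$ and $|(J_2\cdot x)x_4|\le|n_w|\sin\beta<0.54$. Therefore
\begin{equation}\label{e:mono1}
T_2\geq c\ \text{ on the horizontal sides},\qquad T_4\geq c\ \text{ on the vertical sides.}
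\end{equation}
Set $a:=-n_2(V)=\int_{\gamma_2}kT_2$ and $b:=n_4(V)=\int_{\gamma_1}kT_4$. Both numbers have the sign of $k$. By \eqref{e:bc}, $n(V)=(q_1(1-a),-a,-q_3+b\cot\beta,b)$. Since this is a unit vector,
\begin{equation}\label{e:corner}
\frac23\,a(1-2a)+\frac{b(\cos\beta-b)}{\sin^2\beta}=|q|^2-1\,.
\end{equation}
As $|a|,|b|<0.276$, the left hand side has the sign of $k$. So $k>0$ if $\beta<\beta_0$, while $k\equiv0$ and $n\equiv q$ if $\beta=\beta_0$. Moreover $|q|^2-1\le0.05695$, $(|q|^2-1)\sin^2\beta\le0.0197$ and $\cos\beta\geq0.79$. Hence \eqref{e:corner} gives
\[
0\le a<0.11,\qquad0\le b<0.026\,.
\]

{\bf Step 2. The sides.} By \eqref{e:mono1}, $n_2\le0$ on the horizontal sides, and so $J_1\cdot x\geq0$ there. Likewise $n_4\geq0$ and $J_2\cdot x\geq0$ on the vertical sides. It follows that $T_2\le0$ on $\gamma_1$ and $T_4\le0$ on $\gamma_2$. Thus $n_2$ is nonincreasing and $n_4$ is nondecreasing along both $\gamma_1$ and $\gamma_2$, and
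\begin{equation}\label{e:ab}
-a\le n_2\le0\le n_4\le b\qquad\text{on }\gamma_1\cup\gamma_2\,.
\end{equation}
Next, $x\cdot m_i\geq0$, and \eqref{e:open} gives $J_i\cdot m_i\le-c$. Therefore
\begin{equation}\label{e:mono2}
T\cdot m_1\le-c\ \text{ on the horizontal sides},\qquad T\cdot m_2\le-c\ \text{ on the vertical sides.}
\end{equation}
Comparing with the values at $V$, we get $n\cdot m_1\le\frac12$ and $n\cdot m_2\geq-\frac12$ on $\gamma_1\cup\gamma_2$. In other words, $n_1\le q_1(1-|n_2|)$ and $|n_3|\le q_3-n_4\cot\beta$ there. Squaring as in \eqref{e:corner} gives $|n_z|\le q_1$ and $|n_w|\le q_3$. Since $|n|=1$, we conclude that
\begin{equation}\label{e:n13}
1-q_3^2-a^2\le n_1^2\le q_1^2,\qquad\tfrac23-b^2\le n_3^2\le q_3^2\qquad\text{on }\gamma_1\cup\gamma_2\,.
\end{equation}
As $q_3^2\le0.72361$, the claimed lower bounds hold on $\gamma_1\cup\gamma_2$. By symmetry they hold on $\partial\hat F$, and by superharmonicity on $\hat F$.
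\end{proof}

\begin{lemma}\label{l:fine}
If $\beta=\frac\pi5$, then \eqref{e:bounds} and \eqref{e:psi} hold.
\end{lemma}

\begin{proof}
We have $n_2\le0\le n_4$ on $\partial F$ and $|n_4|\le0.032|n_3|$ on $\partial\hat F$. By the maximum principle for quotients, these inequalities hold on $F$. Since $\tan\beta<0.7266$, they give $\mu\le0.579$ and $\mu'\geq0.797$.

We first improve the bound for $a$. Apply Green's identity to $n_1$ and $n_3$. The corner $V$ is removed by a logarithmic cutoff, since $n\in W^{1,2}\cap L^\infty$ and $k$ is integrable on $\gamma_1\cup\gamma_2$. On the other two sides $\partial_\nu n_1=\partial_\nu n_3=0$. By \eqref{e:dn} we get
\[
\frac{\sqrt3}2\int_{\gamma_1}k|n_3|=\sin\beta\int_{\gamma_2}kn_1,\qquad\text{and hence}\qquad\int_{\gamma_2}k\le2.44\int_{\gamma_1}k\,.
\]
On $\gamma_1$ we have $|w|/|z|=\frac12u\sqrt{1+t^2}\le0.45$, so $x_3x_4\le\frac12|w|^2\le0.085$. Also $J_2\cdot x\le0.759|n_3|x_3$. Therefore
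\[
T_4\geq\frac{|n_3|}{|n_w|}(1-0.759\cdot0.085)\geq0.934\qquad\text{on }\gamma_1\,.
\]
It follows that $a\le\int_{\gamma_2}k\le2.62\,b$. If $a\geq0.039$, the left hand side of \eqref{e:corner} would exceed $0.058$. So $a<0.039$, and \eqref{e:n13} gives $n_1\geq0.524$ on $\partial\hat F$, hence on $F$.

Consider the positive superharmonic function $n_1+\sqrt3n_2$. On $\{s=0\}$ it equals $n_1$. On $\gamma_1$ it equals $q_1(1+4n_2)\geq0.487$. On the horizontal sides it is nonincreasing. Indeed, $(J_1\cdot x)/|z|$ increases with $\arg z\in[0,\frac\pi3]$ when $n$ is fixed, so $0\le J_1\cdot x\le\frac12(\sqrt3n_1-n_2)$. As $x_1+\sqrt3x_2\le2$, this gives $T_1+\sqrt3T_2\geq0$. The minimum principle completes the proof of \eqref{e:bounds}.

The upper bound in \eqref{e:psi} holds because $|q|<1.0281$. On $\gamma_1\cup\gamma_2$ we have $n_2^2+n_4^2\le0.0022$, and so
\[
(q_1-n_1)(q_1+n_1)+(q_3-|n_3|)(q_3+|n_3|)=|q|^2-1+n_2^2+n_4^2\le0.05915\,.
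\]
The two differences are nonnegative by \eqref{e:n13}, and the two sums exceed $1.1$. Hence $|q-n|^2\le0.0538^2+0.0022<0.0051$. Since $|q|^2>1.05694$, we obtain $q\cdot n-1=\frac12(|q|^2-1-|q-n|^2)\geq0.0259$ on $\partial\hat F$. Superharmonicity of $q\cdot n$ extends this to $F$.
\end{proof}

\section{Existence of the curved face}\label{s:existence}

\begin{proof}[Proof of Proposition \ref{p:face}]
By Section \ref{s:bounds}, it suffices to find a balanced $\frac\pi5$-quadrilateral which satisfies \eqref{e:open}. We deform $\beta$ from $\beta_0$ to $\frac\pi5$, rescaling $t$ so that the domain is fixed.

\medskip

{\bf Step 1. The Fredholm setting.} Let $\mathcal O$ be the relatively open set of pairs $(u,\beta)\in W^{2,3}\times[\frac\pi5,\beta_0]$ such that $u>0$, \eqref{e:open} holds, and the four angles of $F$ are smaller than $\frac{3\pi}4$. The last condition is automatic for balanced quadrilaterals: three of their angles are right, and by \eqref{e:nu} the angle at $V$ is $\arccos(-\frac13)$.

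The mean curvature and the four conditions \eqref{e:bc} define a smooth map
\[
\mathcal F:\mathcal O\to L^3(D)\times\prod_{\text{sides}}W^{2/3,3}\,,
\]
whose zeros are balanced quadrilaterals. Up to nonvanishing factors and compact terms, $\partial_u\mathcal F$ is the Neumann problem for the induced metric of $F$, whose coefficients belong to $W^{1,3}$.

We use the linear theory on polygons \cite[Chapters 4 and 5]{Grisvard}. At a corner of opening $\omega$, the singular solutions of the Neumann problem have homogeneity $j\pi/\omega$, with $j\geq1$. If $\pi/\omega>2-\frac2p$ at every corner, where $p>2$, then the usual $W^{2,p}$ estimates hold up to the corners and the problem is Fredholm of index zero. Variable coefficients are handled by freezing them. For $p=3$ the condition reads $\omega<\frac{3\pi}4$, so each $\mathcal F(\cdot,\beta)$ is a Fredholm map of index zero.

\medskip

{\bf Step 2. The zero set is compact.} Consider the zeros of $\mathcal F$. Integrating $\Delta n_1=-|S|^2n_1$ and using \eqref{e:mono1}, we get
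\[
\int_F|\nabla n|^2\le C\int_{\gamma_1\cup\gamma_2}k\le C\,.
\]
By \eqref{e:u}, the functions $u$ are bounded in $C^1$ and bounded away from zero.

We claim that the normals are equicontinuous at each $p\in D$. By the Courant--Lebesgue lemma, for small $\delta$ there is $r\in(\delta,\sqrt\delta)$ such that $n$ oscillates by at most $\varepsilon:=C|\log\delta|^{-1/2}$ on $D\cap\partial B_r(p)$. The set $\partial D\cap B_r(p)$ consists of at most two segments. By \eqref{e:mono1}, \eqref{e:mono2} and \eqref{e:bc}, for each segment one of the functions $n_2$, $n_4$, $n\cdot m_1$, $n\cdot m_2$ is monotone on it with speed at least $c|n'|$, and is constant on the other segment. So $n$ oscillates by at most $C\varepsilon$ on the whole boundary of $D\cap B_r(p)$. The maximum principle for the quotients $n_i/n_1$ gives the same bound inside, proving the claim.

By \eqref{e:u}, every sequence of zeros $(u_j,\beta_j)$ has a subsequence converging in $C^1\times\R$. Near any point of $D$, freeze the coefficients of the equation, and linearize the boundary conditions, at the limiting value of $(u,\nabla u)$. In a small neighborhood the errors are bounded by $\varepsilon\|\nabla^2u_j\|_{L^3}+C$, so the linear estimates bound $u_j$ in $W^{2,3}$. For the differences $u_j-u_l$ the errors are bounded by $\varepsilon\|\nabla^2(u_j-u_l)\|_{L^3}+o(1)$, so the convergence holds in $W^{2,3}$. By Lemma \ref{l:rough}, the limit belongs to $\mathcal O$.

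\medskip

{\bf Step 3. The degree.} By Lemma \ref{l:rough} and \eqref{e:u}, the only zero with $\beta=\beta_0$ is $u\equiv q_1/q_3$. It describes a geodesic quadrilateral in the great sphere $q^\perp\cap\St$. An element of the kernel of $\partial_u\mathcal F$ corresponds to a solution $f\in W^{2,3}$ of $\Delta f+2f=0$ with $\partial_\nu f=0$. The sides are geodesic, so Bochner's formula has no boundary terms and gives $\int|\nabla^2f+f\,\mathrm{Id}|^2=0$. Hence $f=e\cdot x$ for some $e\in q^\perp$. The vector $e$ is orthogonal to the conormals of all four sides, and so it vanishes.

Thus the unique zero at $\beta_0$ is nondegenerate. Fredholm maps are locally proper, so by Step 2 Smale's degree modulo $2$ \cite{Smale} is defined in a neighborhood of the zero set and does not depend on $\beta$. It equals $1$ at $\beta_0$. Hence there is a zero with $\beta=\frac\pi5$.
\end{proof}

\section{Two inequalities on the curved face}\label{s:stability}

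In this section $\beta=\frac\pi5$ and $F$ is given by Proposition \ref{p:face}. Let $Z$ be a tangent vector field, smooth on $F\setminus\{V\}$, and let $f$ vanish near $V$. The divergence theorem for $f^2Z$ gives
\begin{equation}\label{e:criterion}
\int_{\partial F}f^2\,Z\cdot\nu\le I(f)+\int_F\Theta(Z)f^2,\qquad\text{where }\Theta(Z):=\dv Z+|Z|^2+2k^2\,.
\end{equation}
We look for fields $Z$ with flux $3\kappa$ such that $\Theta(Z)$ has an upper bound independent of $k$.

\subsection{Two fields with the same flux}
Let $P(z,w):=(z,0)$ and $K:=(0,0,-x_4,x_3)$. Set
\[
\varphi:=Px\cdot n,\qquad\psi:=q\cdot n-1,\qquad y:=\frac{(Px)^\top}\varphi,\qquad U:=-Sy,\qquad U':=-\frac{\nabla\psi}\psi\,.
\]
Since $x\cdot n=0$, we have $\varphi=x_1\mu=x_3\mu'>0$.

\begin{lemma}\label{l:fields}
Both $U\cdot\nu$ and $U'\cdot\nu$ equal $\kappa$ on $\gamma_1\cup\gamma_2$, and they vanish on the other two sides. Moreover, with $\ell:=\varphi^{-2}S(J_2^\top,K^\top)$,
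\[
\dv U=\ell+2k^2+|U|^2,\qquad\dv U'=2k^2\Big(1+\frac1\psi\Big)+|U'|^2\,.
\]
\end{lemma}

\begin{proof}
We have $U\cdot\nu=-\varphi^{-1}Px\cdot\partial_\nu n$ and $U'\cdot\nu=-\psi^{-1}q\cdot\partial_\nu n$. On $\gamma_i$ we use \eqref{e:dn}, together with $Px\cdot m_i=0$ and $q\cdot m_1=-q\cdot m_2=\frac12$. On the other two sides $\partial_\nu n$ is normal to the wall, which contains both $Px$ and $q$.

The formula for $\dv U'$ follows from $\Delta\psi=-2k^2(1+\psi)$. For $U$, recall that $S$ is trace-free and divergence-free, and note that
\[
\nabla_v(Px)^\top=(Pv)^\top-|z|^2v-\varphi Sv,\qquad\nabla\varphi=(Pn)^\top-\varphi U\,.
\]
These give $\dv U=\varphi^{-1}\langle S,N\rangle+2k^2+|U|^2$, where $N$ is the bilinear form
\[
N(v,v'):=v\cdot v'-Pv\cdot v'+\varphi^{-1}(Px\cdot v)(Pn\cdot v')\,.
\]
Tangent vectors are orthogonal to $x$ and $n$, and $\varphi=-w\cdot n_w$. Therefore
\[
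N(v,v')=v_w\cdot v'_w-\frac{(w\cdot v_w)(n_w\cdot v'_w)}{w\cdot n_w}=\frac{(J_2\cdot v)(K\cdot v')}\varphi\,.\qedhere
\]
\end{proof}

Next we estimate the coefficients. Set
\[
A:=\frac{1+s^2}{\mu^2},\qquad B:=\frac{1+t^2}{\mu'^2},\qquad X:=\varphi^{-2},\qquad\Lambda:=\varphi^{-2}|J_2^\top||K^\top|\,.
\]
Then $|z|^2=\varphi^2A$, $|w|^2=\varphi^2B$, $X=A+B$, and $|\ell|\le k\Lambda$. By \eqref{e:bounds},
\begin{equation}\label{e:ranges}
\begin{gathered}
0.487\le\mu\le|n_z|,\qquad0.797\le\mu'\le|n_w|,\qquad|n_z|^2\le0.3342,\qquad|n_w|^2\le0.7255,\\
A\le16.87,\qquad1.378\le B\le2.406\,.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:coeff}
We have $|y|^2\le1.11$ and $X\le\Lambda^2\le1.202X-0.88\le22.4$.
\end{lemma}

\begin{proof}
Since $|(Px)^\top|^2=|z|^2|w|^2-\varphi^2$, we have $|y|^2=\frac{AB}{A+B}-1\le1.11$. Next, $J_2\cdot x=K\cdot n$, and the square of this number is $|w|^2|n_w|^2-\varphi^2$. Hence
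\[
\Lambda^2=(1+A|n_w|^2)(1+B|n_z|^2)=X+(A|n_z|^2-1)(B|n_w|^2-1)\,.
\]
The last two factors are nonnegative. The first is at most $0.3342(X-1.378)-1$. The second equals $(t|n_3|+n_4)^2/(|n_3|-tn_4)^2$, which is at most $0.604$ by \eqref{e:bounds}.
\end{proof}

The next lemma combines $U$ and $U'$ so that the large term $2k^2/\psi$ absorbs all the other quadratic terms.

\begin{lemma}\label{l:main}
Let $\theta:=(0.0242/\psi)^6$, $L:=\frac3{1-\theta}$, and $Z_0:=LU-(L-3)U'$. Then $Z_0\cdot\nu=3\kappa$ on $\gamma_1\cup\gamma_2$, and $Z_0\cdot\nu=0$ on the other two sides. For every smooth tangent field $W$,
\begin{equation}\label{e:Theta}
\Theta(Z_0+W)\le\frac1{16}\Big(\frac{\ell+2U\cdot W}k\Big)^2+\frac32|W|^2+\dv W\,.
\end{equation}
\end{lemma}

\begin{proof}
The boundary values follow from Lemma \ref{l:fields}. By \eqref{e:psi}, $0.4\le\theta\le\frac23$. Hence $L\geq5$ and $0<\chi:=L-3=\theta L\le6$. The function $\theta(1-\theta)/\psi$ is a constant multiple of $\theta^{7/6}(1-\theta)$. Its minimum over the interval \eqref{e:psi} is therefore attained at an endpoint, and both endpoint values exceed $8.5$.

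The exponent $6$ is chosen so that $\nabla L=2\chi LU'$. This makes the terms containing $U\cdot U'$ cancel, and Lemma \ref{l:fields} gives
\[
\begin{split}
\Theta(Z_0+W)={}&L(\ell+2U\cdot W)+(L^2+L)|U|^2+8k^2-\frac{2\chi}\psi k^2\\
&-\chi(\chi+7)|U'|^2-2\chi U'\cdot W+|W|^2+\dv W\,.
\end{split}
\]
The two terms containing $U'$ add up to at most $\frac\chi{\chi+7}|W|^2\le\frac12|W|^2$. Since $|U|=k|y|$, the last three terms of the first line add up to
\[
-L^2k^2\Big(\frac{2\theta(1-\theta)}{3\psi}-\Big(1+\frac1L\Big)|y|^2-\frac8{L^2}\Big)\le-L^2k^2\Big(\frac{17}3-1.2\cdot1.11-0.32\Big)\le-4L^2k^2\,.
\]
We conclude with the inequality $\xi Lk-4L^2k^2\le\xi^2/16$.
\end{proof}

\subsection{Proof of Proposition \ref{p:ineq}}

{\bf Step 1. The inequality \eqref{e:even}.} Lemmas \ref{l:coeff} and \ref{l:main} give $\Theta(Z_0)\le\Lambda^2/16\le1.4$. By \eqref{e:criterion},
\begin{equation}\label{e:first}
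I(f)+1.4\int_Ff^2\geq3\int_{\gamma_1}\kappa f^2+3\int_{\gamma_2}\kappa f^2\,.
\end{equation}
Now let $\Phi:=5n_1+n_3$. By \eqref{e:bounds} and \eqref{e:ranges}, $1.768\le\Phi\le2.08$. We have $\Theta(\nabla\log\Phi)=0$, and \eqref{e:dn} gives
\[
\partial_\nu\log\Phi=\kappa\Big(\frac{5\sqrt3}\Phi-1\Big)\geq3\kappa\ \text{ on }\gamma_1,\qquad\partial_\nu\log\Phi=-\kappa\Big(1+\frac{2\sin\beta}\Phi\Big)\geq-\frac53\kappa\ \text{ on }\gamma_2\,.
\]
On the other two sides $\partial_\nu\Phi=0$. Hence
\begin{equation}\label{e:jacobi}
I(f)\geq3\int_{\gamma_1}\kappa f^2-\frac53\int_{\gamma_2}\kappa f^2\,.
\end{equation}
Adding $\frac17$ of \eqref{e:first} to $\frac67$ of \eqref{e:jacobi}, we get \eqref{e:even}, even with $0.2$ in place of $\lambda$.

\medskip

{\bf Step 2. The flat sector.} Let $h(s):=0.137-0.016s^2$, and assume $f_0^2=2f^2$ on $\gamma_2$. We claim that
\begin{equation}\label{e:sector}
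\int_{F_2}\big(|\nabla f_0|^2+\lambda f_0^2\big)\geq\tan\beta\int_{\gamma_2}f^2h(s)\,ds\,,
\end{equation}
where $ds$ refers to the coordinate $s$ and not to arclength.

Let $d$ be the distance from the apex of $F_2$, so that $\cos d=|w|$. On $\gamma_2$ we have $B\geq2.105$, so $|w|^2=B/(A+B)\geq0.11$. Hence $\tan^2\frac d2\le0.51$ on $F_2$. The field $Z:=0.22\tan\frac d2\,\nabla d$ has divergence $0.22$, and so $\dv Z+|Z|^2\le\lambda$. Its flux vanishes on the two radial sides of $F_2$. Through $\gamma_2$ it is $0.22(1-\cos d)$ per unit of $\arg z=\arctan s$. As in \eqref{e:criterion}, the left hand side of \eqref{e:sector} is thus at least
\[
0.44\int_{\gamma_2}f^2\,\frac{1-|w|}{1+s^2}\,ds\,.
\]
Set $\sigma:=1+s^2\in[1,4]$ and $c:=0.805$. By \eqref{e:ranges}, $|w|^2\le c/(\sigma+c)$. Therefore
\[
\frac\sigma{1-|w|}\le\sigma+c+\sqrt{c(\sigma+c)}\le6.772-1.2(4-\sigma)\,,
\]
where we used concavity and the tangent line at $\sigma=4$. Since $h=0.089+0.016(4-\sigma)$, multiplying out gives $h\sigma/(1-|w|)\le0.603<0.44\cot\beta$. This proves \eqref{e:sector}.

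\medskip

{\bf Step 3. The field $W$.} We now spread the boundary term of \eqref{e:sector} over $F$. By \eqref{e:graph} and \eqref{e:u}, the area element of $F$ is $\rho\,ds\,dt$, with $\rho^{-1}=\mu^2\mu'^2X^{3/2}$. Let $g(s):=0.016(s-\frac13s^3)$ and
\[
W:=W_1+W_2,\qquad W_1:=-\rho^{-1}t\,h(s)\,\partial_t,\qquad W_2:=\rho^{-1}g(s)\,\partial_s\,.
\]
The flux of $W$ through $\gamma_2$ is $-\tan\beta\,h(s)\,ds$. It vanishes on the other three sides, because $g(0)=g(\sqrt3)=0$. By \eqref{e:ranges},
\begin{equation}\label{e:divW}
\dv W=\rho^{-1}(g'-h)=-0.121\,\rho^{-1}\le-0.0182\,X^{3/2}\,.
\end{equation}
Since $s=x_2/x_1$ and $t=x_4/x_3$, we have
\[
\rho^{-1}|\partial_t|=|\nabla s|\le\mu\sqrt{(1+s^2)X},\qquad\rho^{-1}|\partial_s|=|\nabla t|\le\mu'\sqrt{(1+t^2)X}\,.
\]
Moreover $h\sqrt{1+s^2}\le0.1822$ and $0\le g\le0.0107$. Thus $\eta_i:=|W_i|$ satisfy
\begin{equation}\label{e:eta}
\eta_1\le0.106\,t\sqrt X\le0.0771\sqrt X,\qquad\eta_2\le0.0113\sqrt X\,.
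\end{equation}

{\bf Step 4. The inequality \eqref{e:odd}.} Let $e:=J_2^\top/|J_2^\top|$, so that $W_1=-\eta_1e$. Then
\[
\ell+2U\cdot W_1=S(e,v),\qquad\text{where }v:=\Lambda\frac{K^\top}{|K^\top|}+2\eta_1y\,.
\]
The two summands of $v$ partly cancel. Indeed $K^\top=K-(K\cdot n)n$, so $K^\top\cdot y=-K\cdot n\le-|n_3|x_4$. Using $|K^\top|\le|w|$, $\Lambda\geq\sqrt X$ and \eqref{e:eta}, we find
\[
-\Lambda\frac{K^\top\cdot y}{|K^\top|}\geq\frac{0.816\,t}{\sqrt{1+t^2}}\sqrt X\geq0.66\,t\sqrt X\geq6.2\,\eta_1\,.
\]
As $|y|^2\le1.11$, this gives $|v|^2\le\Lambda^2-20\eta_1^2$. By Lemma \ref{l:coeff} and \eqref{e:eta},
\[
\Big(\frac{\ell+2U\cdot W}k\Big)^2\le\big(|v|+2|y|\eta_2\big)^2\le\Lambda^2-20\eta_1^2+0.053X\le1.255X-0.88-20\eta_1^2\,.
\]
Inserting this and \eqref{e:divW} in \eqref{e:Theta}, we obtain
\[
\begin{split}
\Theta(Z_0+W)&\le\frac{1.255X-0.88}{16}+\frac14\eta_1^2+3\eta_1\eta_2+\frac32\eta_2^2-0.0182X^{3/2}\\
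&\le0.083X-0.0182X^{3/2}-0.055\le\frac{4\cdot0.083^3}{27\cdot0.0182^2}-0.055<0.21\,.
\end{split}
\]
Hence \eqref{e:criterion} gives
\[
I(f)+\lambda\int_Ff^2\geq3\int_{\gamma_1\cup\gamma_2}\kappa f^2-\tan\beta\int_{\gamma_2}f^2h(s)\,ds\,.
\]
Adding \eqref{e:sector} proves \eqref{e:odd}. \qed

\section{The second variation of a Plateau cone}\label{s:second}

\begin{proof}[Proof of Proposition \ref{p:second}]
If $e_1,e_2,e_3$ is an orthonormal tangent frame of $E$, then
\[
\delta^2E(Y)=\int_E\Big(\sum_i(n\cdot\partial_{e_i}Y)^2+(\dv_EY)^2-\sum_{i,j}(e_i\cdot\partial_{e_j}Y)(e_j\cdot\partial_{e_i}Y)\Big)\,.
\]
This expression is continuous for the $W^{1,2}(E)$ norm. The closed rays through the vertices of $\Sigma$ have codimension two in $E$, and hence zero capacity. By a logarithmic cutoff and Fatou's lemma, we may assume that $Y$ vanishes near them.

On each face of $E$ write $Y=fn+\xi$, with $\xi$ tangent. By the Gauss and Codazzi equations, the integrand equals
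\[
|\nabla f|^2-|S|^2f^2+\dv\big(\xi\dv\xi-\nabla_\xi\xi-2fS\xi\big)\,.
\]
Let $\Gamma$ be the cone over an edge, $H$ its mean curvature vector, and $Y_\Gamma$ the part of $Y$ tangent to it. The divergence term contributes the boundary integrand
\[
-f(Y\cdot\nu)S(\nu,\nu)-fS(Y_\Gamma,\nu)+(Y\cdot\nu)\dv_\Gamma Y-\nu\cdot\partial_{Y_\Gamma}Y\,.
\]
Orient the three faces along $\Gamma$ so that the frames $(n_j,\nu_j)$ differ by rotations of $\frac{2\pi}3$. Then $\sum\nu_j=0$, $\sum f_j=0$, and $S_j(Y_\Gamma,\nu_j)$ does not depend on $j$. So the last three terms cancel in the sum over $j$. By minimality $S_j(\nu_j,\nu_j)=H\cdot n_j$. The tensor $\sum_jn_j\otimes n_j\otimes\nu_j$ is symmetric, and therefore
\[
-\sum_j(Y\cdot n_j)(H\cdot n_j)(Y\cdot\nu_j)=-\sum_jf_j^2\,H\cdot\nu_j\,.
\]
At the point $rx$, with $x\in\Sigma$, we have $-H\cdot\nu_j=k_g(x)/r$. In polar coordinates we conclude that
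\[
\delta^2E(Y)=\int_0^\infty\Big(r^2\int_\Sigma(\partial_rf)^2+Q\big(f(r\,\cdot)\big)\Big)dr\,.
\]
Hardy's inequality $\int_0^\infty r^2(\partial_rf)^2\,dr\geq\frac14\int_0^\infty f^2\,dr$ completes the proof.
\end{proof}

\end{document}
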